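\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\wt}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\df}{\stackrel{\rm def}{=}}

\begin{document}

\title[Analyticity up to the free boundary]{Analyticity up to the free boundary for the porous medium and thin-film equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the porous medium equation and the thin-film equation with linear mobility, in any dimension, near a regular point of the free boundary. We prove that the pressure, respectively the square root of the film height, of every local solution extends analytically across the free boundary in all space variables, and is of Gevrey class $2$, respectively $4$, in time. These indices are optimal: we determine exactly which free boundaries occur. Compactly supported solutions with regular free boundary are analytic in time as well. In particular, after a finite time, the pressure of any compactly supported solution of the porous medium equation is real analytic on the closure of its positivity set.
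\end{abstract}

\maketitle

\section{Introduction and main results}

We consider two degenerate parabolic equations in $\R^n$, $n\geq1$: the porous medium equation
\begin{equation}\label{pme0}
\partial_t\rho=\Delta\rho^m,\qquad m>1,
\end{equation}
and the thin-film equation with linear mobility and zero contact angle,
\begin{equation}\label{tfe0}
\partial_th+\operatorname{div}(h\nabla\Delta h)=0.
\end{equation}
They model a gas in a porous medium and a thin viscous layer in a Hele-Shaw cell; see \cite{Va,GKO}. Supports propagate with finite speed, so nonnegative solutions have a free boundary. The quantities that vanish linearly there are the pressure $v=\frac{m}{m-1}\rho^{m-1}$ and $v=\sqrt h$. In $\{v>0\}$ they satisfy, respectively,
\begin{align}
\partial_tv&=(m-1)v\Delta v+\abs{\nabla v}^2,\label{pme}\\
\partial_tv&=-\nabla v\cdot\nabla\Delta(v^2)-\tfrac12v\Delta^2(v^2).\label{tfe}
\end{align}
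We write $2\ell$ for the order of the equation, so $\ell=1$ for \eqref{pme} and $\ell=2$ for \eqref{tfe}.

Smooth solutions of a nondegenerate parabolic equation with analytic nonlinearity are analytic in space, locally uniformly in time \cite{Fr}. Kinderlehrer and Nirenberg \cite{KN} proved this up to the boundary for second order equations, which gives the spatial analyticity of the free boundary in the Stefan problem. In \eqref{pme} and \eqref{tfe}, by contrast, the coefficient of the highest derivatives vanishes on the free boundary, and these results do not apply.

The regularity of the free boundary for \eqref{pme0} has a long history. In dimension one, Angenent \cite{An} proved that the interface is analytic after the waiting time. In higher dimensions, H\"older continuity is due to Caffarelli and Friedman \cite{CF}. Lipschitz and $C^{1,\alpha}$ regularity for large times were obtained in \cite{CVW,CW}, and smoothness by Daskalopoulos and Hamilton \cite{DH} and by Koch \cite{Ko}. Kienzler, Koch and V\'azquez \cite{KKV} then proved that flat free boundaries are smooth and that every compactly supported solution eventually has a pressure which is $C^\infty$ up to the free boundary. For \eqref{tfe0}, solutions that are smooth up to the contact line were constructed in \cite{GKO,Jo,Se}.

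Less is known about analyticity. Following Koch \cite{Ko}, Kienzler \cite{Ki} proved that solutions of \eqref{pme0} close to a flat front are analytic in time and in the tangential directions. John \cite{Jo} and Seis \cite{Se} did the same for solutions of \eqref{tfe0} close to a stationary or a self-similar one. These results concern global solutions of the Cauchy problem and give the analyticity of the level sets. They do not cover the direction normal to the free boundary. As far as we know, it has remained open for $n\geq2$ whether $v$ itself is analytic up to the free boundary, and for local solutions nothing beyond $C^\infty$ was available even for the free boundary.

This paper settles both questions. We follow the scheme by which Li, Xu and Zhang \cite{LXZ} reach a no-slip wall for the anisotropic Navier-Stokes system. They assign different Gevrey indices to different variables and first estimate the time and tangential derivatives. They then use the equation to pay for normal derivatives with time derivatives. In their setting this last step solves the equation for the second normal derivative, which is impossible here. We show that the exchange survives the degeneracy if the whole normal part of the operator is inverted, and that its rate is $2\ell$ derivatives in the square root of the distance to the boundary for one time derivative. Hence Gevrey class $2\ell$ in time, which local solutions turn out to have, is exactly what normal analyticity requires.

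\medskip
\noindent\textbf{Notations.}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item We write $x=(x',x_n)$ and $y=(y',z)$ for points of $\R^{n-1}\times\R$, and $e_n=(0,1)$. The symbols $\nabla,\Delta,\partial^\alpha$ refer to all space variables, and $\nabla',\Delta'$ to the first $n-1$.
\item For $\gamma=(j,\alpha')\in\mathbb Z_+\times\mathbb Z_+^{n-1}$ and $\sigma\in\{1,2\ell\}$ we put
\[
T^\gamma\df\partial_t^j\partial_{y'}^{\alpha'},\qquad\wt\gamma\df\sigma j+\abs{\alpha'}.
\]
Unless stated otherwise, $\sigma=2\ell$.
\item $Q_r\df\{\abs t<r,\ \abs{y_i}<r\text{ for }i<n,\ 0\leq z<r\}$.
\end{enumerate}

\begin{definition}
A function $f(t,x)$ belongs to $G^{\sigma,1}$ near a point if, in a neighborhood of that point and for some $C$,
\[
\forall\,(j,\alpha),\qquad\abs{\partial_t^j\partial^\alpha f}\leq C^{j+\abs\alpha+1}(\sigma j+\abs\alpha)!.
\]
Equivalently, $f$ is holomorphic in $x$ on a fixed complex neighborhood, on which $\abs{\partial_t^jf}\leq C^{j+1}(j!)^\sigma$. Thus $G^{1,1}$ is the analytic class.
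\end{definition}

\begin{definition}
Let $v\geq0$ solve \eqref{pme} or \eqref{tfe} in $\{v>0\}$. A point $P$ is a regular free boundary point if, near $P$, $v=\max(\tilde v,0)$ with $\tilde v\in C^\infty$, $\tilde v(P)=0$ and $\nabla\tilde v(P)\neq0$.
\end{definition}

Our three main results concern local regularity, its optimality, and analyticity in time.

\begin{theorem}[Analyticity in space]\label{thm:space}
Near a regular free boundary point, $\tilde v$ can be chosen in $G^{2\ell,1}$. In particular, at each time the free boundary is analytic there, and $v$ extends analytically across it.
\end{theorem}

\begin{theorem}[Characterization of regular free boundaries]\label{thm:char}
Let $\phi(t,x')$ be smooth near the origin, with $\phi(0)=0$ and $\nabla'\phi(0)=0$, and let $\Gamma=\{x_n=\phi(t,x')\}$. Consider local solutions with free boundary $\Gamma$ which are positive above $\Gamma$ and regular at the origin.
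\begin{enumerate}[(i),leftmargin=*]
\item Equation \eqref{pme} has such a solution if and only if $\phi\in G^{2,1}$ and $\partial_t\phi(0)<0$.
\item Equation \eqref{tfe} has such a solution with $\partial_{x_n}\tilde v|_\Gamma=\psi(t,x')$ if and only if $\phi,\psi\in G^{4,1}$ and $\psi(0)>0$.
\item In both cases the solution is unique near the origin. If the data are analytic, then $\tilde v$ can be chosen analytic in $(t,x)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Analyticity in space and time]\label{thm:time}
Let $I$ be an open interval, and let $v\geq0$ be continuous on $I\times\R^n$ and a smooth solution of \eqref{pme} or \eqref{tfe} in $\{v>0\}$. Suppose that $\{v>0\}$ is bounded in $x$ and that all its boundary points in $I\times\R^n$ are regular. Then $v|_{\{v>0\}}$ extends to a real analytic function of $(t,x)$ near every point of its closure in $I\times\R^n$.
\end{theorem}

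It is proved in \cite{KKV} that for nonnegative, bounded, compactly supported initial data there is a time $T$ after which the pressure is $C^\infty$ up to the free boundary, with nonzero gradient there. Theorem \ref{thm:time} therefore gives the following.

\begin{corollary}
For such data and $t>T$, the pressure of the solution of \eqref{pme0} is real analytic in $(t,x)$ on the closure of its positivity set.
\end{corollary}

\begin{remark}
The index $2\ell$ in Theorem \ref{thm:space} cannot be lowered: in Theorem \ref{thm:char} one may take $\phi=\phi(t)$ of Gevrey class $2\ell$ and of no smaller class. The fronts of \cite{Ki} have an analytic free boundary, so Theorem \ref{thm:char}(iii) shows that their pressure is analytic in all variables. We do not treat singular free boundary points. Nor do we treat other mobilities, for which solutions need not be smooth at the contact line \cite{GGKO}.
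\end{remark}

\begin{remark}
Theorem \ref{thm:space} is deduced from results on a class of fully nonlinear equations (Theorems \ref{thm:tan} and \ref{thm:CK}). After the transformation of Lemma \ref{lem:hod} and a dilation of $y'$, this class also contains the following two equations.
\begin{enumerate}[(a),leftmargin=*]
\item The evolutionary $p$-Laplace equation with $p>2$. Its pressure solves $\partial_tv=\frac{p-2}{p-1}v\Delta_pv+\abs{\nabla v}^p$, and $b=\frac{p-1}{p-2}$ in \eqref{adm}.
\item The Alt-Phillips equation $\Delta u=u^q$ with $\abs q<1$. For $\beta=\frac2{1-q}$, the function $v=u^{1/\beta}$ is a stationary solution of $\partial_tv=v\Delta v+(\beta-1)\abs{\nabla v}^2-\beta^{-1}$, and $b=2(\beta-1)$. Hence the regular free boundaries shown to be smooth in \cite{RR} are analytic.
\end{enumerate}
\end{remark}

\begin{remark}
Several of our tools are classical. The hodograph transformation and the weighted spaces are those of \cite{DH,Ko,Jo}, and the induction on nested domains goes back to Friedman \cite{Fr}. The majorant algebra of Section \ref{sec:normal} is of Wagschal's type \cite{Wa}, and the Cauchy problem solved there is a Gevrey variant of the Fuchsian problems of Baouendi and Goulaouic \cite{BG2}. For degenerate \emph{elliptic} equations, analyticity up to the boundary was proved in \cite{BG1} for linear operators and in \cite{HL} for certain Monge-Amp\`ere equations.
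\end{remark}

Section \ref{sec:red} reduces Theorems \ref{thm:space} and \ref{thm:char} to two statements in a half-space, which are proved in Sections \ref{sec:tan} and \ref{sec:normal}. Theorem \ref{thm:time} is proved in Section \ref{sec:time}. Two appendices contain elementary inequalities. The letter $C$ denotes constants which may depend on the equation and on the solution, but never on $\gamma$ or on the parameters $N,A,\kappa,\delta,\eps,R$ introduced below.

\section{Proof of Theorems \ref{thm:space} and \ref{thm:char}: reduction to a half-space}\label{sec:red}

\subsection{A class of degenerate equations}

For $b>0$ and $0\leq i\leq2\ell$ we define
\begin{equation}\label{defD}
\LL_b\df z\Delta+b\partial_z,\qquad
\D_iu\df\big(z^{(\abs\alpha+i-\ell)_+}\partial^\alpha u\big)_{\abs\alpha\leq2\ell-i},
\end{equation}
and $\D u\df(\partial_tu,\D_0u)$. The index $i$ counts missing derivatives: if $\abs{\alpha'}=i$, every entry of $\D_i\partial_{y'}^{\alpha'}u$ is an entry of $\D_0u$. Note also that $T^\gamma$ commutes with $\D$. We study the equation
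\begin{equation}\label{gen}
\partial_tw=F(t,y,\D_0w).
\end{equation}

\begin{definition}
The function $F(t,y,\zeta)$, $\zeta=(\zeta_\alpha)_{\abs\alpha\leq2\ell}$, is admissible at $\zeta^0$ if it is real analytic near $(0,0,\zeta^0)$ and, for some $b,c>0$,
\begin{equation}\label{adm}
\sum_{\abs\alpha\geq\ell}\partial_{\zeta_\alpha}F(0,0,\zeta^0)\,z^{\abs\alpha-\ell}\partial^\alpha=-c\,(-\LL_b)^\ell.
\end{equation}
\end{definition}

\begin{theorem}[Time and tangential derivatives]\label{thm:tan}
Let $w$ be a smooth solution of \eqref{gen} in some $Q_r$, and let $F$ be admissible at $\D_0w(0)$. Then, in a smaller box,
\[
\forall\,\gamma,\qquad\abs{T^\gamma\D w}\leq C^{\wt\gamma+1}\wt\gamma!.
\]
\end{theorem}

\begin{theorem}[Cauchy problem in the normal variable]\label{thm:CK}
Let $\sigma\in\{1,2\ell\}$ and
\[
w^0=\sum_{i<\ell}\phi_i(t,y')z^i+\phi_\ell z^\ell,\qquad\phi_i\in G^{\sigma,1}\ (i<\ell),\quad\phi_\ell\in\R.
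\]
Suppose that $F$ is admissible at $\D_0w^0(0)$ and that $w^0$ satisfies \eqref{gen} at the origin. Then \eqref{gen} has a solution $w\in G^{\sigma,1}$ in a full neighborhood of the origin, with
\begin{equation}\label{data}
\partial_z^i(w-w^0)|_{z=0}=0\quad(i<\ell),\qquad\partial_z^\ell(w-w^0)(0)=0.
\end{equation}
Every smooth solution in some $Q_r$ that satisfies \eqref{data} coincides with $w$ in a smaller box.
\end{theorem}

\subsection{The hodograph transformation}

Let the origin be a regular free boundary point. By a rotation and the symmetry $v\mapsto\lambda v(\lambda^\ell t,x)$, we may assume $\nabla\tilde v(0)=e_n$. Define $w$ by
\begin{equation}\label{hod}
\tilde v\big(t,y',w(t,y',z)\big)=z,\qquad\text{so that}\quad\nabla w(0)=e_n.
\end{equation}

\begin{lemma}\label{lem:hod}
Under \eqref{hod}, each of \eqref{pme} and \eqref{tfe} is equivalent to an equation \eqref{gen}, where $F$ is admissible at $\D_0w(0)$ for every smooth $w$ with $\nabla w(0)=e_n$. One has $b=\frac1{m-1}$ for \eqref{pme} and $b=2$ for \eqref{tfe}. At the origin the two equations read, respectively,
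\begin{equation}\label{origin}
\partial_tw=-1,\qquad\partial_tw=-6\partial_z^2w-2\Delta'w.
\end{equation}
Moreover, $w\in G^{\sigma,1}$ implies $\tilde v\in G^{\sigma,1}$.
\end{lemma}

\begin{proof}
We have $\partial_t\tilde v=-w_t/w_z$ and $\nabla\tilde v=(-\nabla'w,1)/w_z$. Equation \eqref{pme} becomes
\[
w_t=(m-1)z\Big(\Delta'w-\frac{2\nabla'w\cdot\nabla'w_z}{w_z}+\frac{1+\abs{\nabla'w}^2}{w_z^2}w_{zz}\Big)-\frac{1+\abs{\nabla'w}^2}{w_z}.
\]
The left side of \eqref{adm} is thus $(m-1)z\Delta+\partial_z$.

The right side of \eqref{tfe} is a linear combination of contractions of
\[
\nabla v\,\nabla v\,\nabla^2v,\qquad v\,\nabla v\,\nabla^3v,\qquad v\,\nabla^2v\,\nabla^2v,\qquad v^2\nabla^4v.
\]
By the chain rule, $\nabla^kv$ is a sum of products $\nabla^{k_1}w\cdots\nabla^{k_s}w$ with $k_a\geq2$ and $\sum(k_a-1)=k-1$, whose coefficients are analytic in $\nabla w$. Since $v=z$, the equation takes the form
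\[
w_t=\sum_{2\leq\abs\alpha\leq4}a_\alpha(\nabla w)z^{\abs\alpha-2}\partial^\alpha w+zF_1(z,\D_0w)
\]
with $a_\alpha$ and $F_1$ analytic, where $zF_1$ collects the terms that are at least quadratic in derivatives of order $\geq2$. So the left side of \eqref{adm} depends only on $\nabla w(0)$, and we may compute it at the stationary solution $w=z$, $v=x_n$. There the linearization of the right side of \eqref{tfe} is
\[
u\mapsto-2\partial_z\Delta(zu)-z\Delta^2(zu)=-\LL_2^2u,
\]
because $\Delta(zu)=\LL_2u$. This proves admissibility. As $\LL_2^2=6\partial_z^2+2\Delta'$ on $z=0$, it also gives \eqref{origin}.

Finally, if $w\in G^{\sigma,1}$, then for a small fixed circle and complex $x$ near $0$,
\[
\tilde v(t,x)=\frac1{2\pi i}\oint\frac{z\,w_z(t,x',z)}{w(t,x',z)-x_n}\,dz.
\]
The denominator stays away from zero, so the integrand is uniformly of Gevrey class $\sigma$ in $t$ and holomorphic in $x$.
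\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:space} and \ref{thm:char}]
Let $v$ be regular at the origin. By Lemma \ref{lem:hod} and Theorem \ref{thm:tan}, the traces $\partial_z^iw|_{z=0}$, $i<\ell$, belong to $G^{2\ell,1}$. Theorem \ref{thm:CK} then shows that $w|_{z\geq0}$ is the restriction of a function in $G^{2\ell,1}$, and Theorem \ref{thm:space} follows from Lemma \ref{lem:hod}. Since $\phi=w|_{z=0}$ and $\psi=1/w_z|_{z=0}$, we also obtain, using \eqref{origin}, the necessity in Theorem \ref{thm:char}(i) and (ii).

Conversely, let the data be given. By scaling we may assume $\partial_t\phi(0)=-1$ in case (i) and $\psi(0)=1$ in case (ii). Take $w^0=\phi+z$ in case (i). In case (ii) take $w^0=\phi+z/\psi+\phi_2z^2$, with the constant $\phi_2$ determined by \eqref{origin}. Theorem \ref{thm:CK} provides a solution, which is analytic if the data are. Any other regular solution with the same data satisfies \eqref{data}, because the equation at the origin determines $\partial_z^\ell w(0)$. This proves uniqueness.
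\end{proof}

\section{Proof of Theorem \ref{thm:tan}: time and tangential derivatives}\label{sec:tan}

\subsection{Auxiliary norms}

With $b$ as in \eqref{adm}, put
\[
\norm f^2\df\int_{z>0}\abs f^2z^{b-1}\,dt\,dy,\qquad\norm f_k\df\sum_{\abs\mu\leq k}\norm{\partial_{t,y}^\mu f}.
\]
We write $\norm f_{k,r}$ when the integrals are taken over $Q_r$. A \emph{test function} is a real function, smooth on $\{z\geq0\}$, with compact support in $\{0\leq z\leq1\}$. It need not vanish on $z=0$. One integration by parts gives Hardy's inequality for test functions:
\begin{equation}\label{hardy}
\norm{z^ag}\leq C\norm{z^{a+1}\partial_zg},\qquad a\geq0.
\end{equation}
The next lemma is proved in Appendix \ref{app:sob}.

\begin{lemma}\label{lem:sob}
\begin{enumerate}[(i),leftmargin=*]
\item For test functions,
\[
\norm{\D_iu}_k\leq C\sum_{\abs\mu\leq k}\norm{z^\ell\nabla^{2\ell-i}\partial_{t,y}^\mu u},
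\]
and the reverse inequality holds for $i=0$.
\item Fix $r_0\leq\frac12$. For $\frac{r_0}2\leq r\leq r_0$, $1\leq i\leq2\ell$, $0<\eps\leq1$ and smooth $u$,
\[
\norm{\D_iu}_{k,r}\leq C\eps^i\norm{\D_0u}_{k,r}+C\eps^{i-2\ell}\norm u_{k,r}.
\]
\item There is an integer $M=M(n,b)$ such that, for the same $r$,
\[
\norm f_{L^\infty(Q_r)}\leq C\norm f_{M,r},\qquad\norm{fg}_{M,r}\leq C\norm f_{M,r}\norm g_{M,r}.
\]
\end{enumerate}
\end{lemma}

\subsection{Estimates on the linearized operator}

\begin{lemma}[Estimate on the model operator]\label{lem:model}
Let $L_0=\partial_t+c(-\LL_b)^\ell$. For every $k$ there is a constant $C$ such that $\norm{\D u}_k\leq C\norm{L_0u}_k$ for all test functions.
\end{lemma}

\begin{proof}
{\it Step 1.} For $b'\geq b$ and $a\geq1$, integration by parts gives
\begin{gather*}
\int(\LL_{b'}u)\,u_z\,z^{b-1}=\Big(b'-\frac b2\Big)\norm{u_z}^2+\frac b2\norm{\nabla'u}^2,\\
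\norm{z^a\nabla^2u}^2=\norm{z^a\Delta u}^2+(2a+b-1)\int z^{2a+b-2}\big(u_z\Delta u-\nabla u\cdot\nabla u_z\big).
\end{gather*}
The second identity implies
\begin{equation}\label{hess}
\norm{z^a\nabla^2u}\leq C\norm{z^a\Delta u}+C\norm{z^{a-1}\nabla u}.
\end{equation}
Together with the first, it yields $\norm{\nabla u}+\norm{z\nabla^2u}\leq C\norm{\LL_{b'}u}$. Next,
\begin{equation}\label{comm}
\partial^\alpha\LL_bu=\LL_{b+\alpha_n}\partial^\alpha u+\alpha_n\Delta'\partial^{\alpha-e_n}u.
\end{equation}
The last term is a sum of first derivatives of functions $\partial^\beta u$ with $\abs\beta=\abs\alpha$ and $\beta_n=\alpha_n-1$. Induction on $\alpha_n$ therefore gives, for every $q\geq0$,
\begin{equation}\label{ell1}
\norm{\nabla^{q+1}u}+\norm{z\nabla^{q+2}u}\leq C\norm{\nabla^q\LL_bu}.
\end{equation}

{\it Step 2.} We claim that
\begin{equation}\label{ell2}
\norm{z^\ell\nabla^{q+2\ell}u}\leq C\norm{\nabla^q\LL_b^\ell u}.
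\end{equation}
For $\ell=1$ this is contained in \eqref{ell1}. For $\ell=2$ let $g=\LL_bu$. Applying \eqref{ell1} to $g$ and to $u$, we bound $\norm{z\nabla^{q+2}g}$ and $\norm{z\nabla^{q+3}u}$ by the right side of \eqref{ell2}. By \eqref{comm}, these two quantities control $\norm{z^2\Delta\nabla^{q+2}u}$. Now use \eqref{hess} with $a=2$.

{\it Step 3.} The operator $\LL_b=z^{1-b}\operatorname{div}(z^b\nabla\,\cdot\,)$ is symmetric for $\norm\cdot$, and $\partial_t$ is antisymmetric. Hence
\begin{equation}\label{orth}
\norm{L_0u}^2=\norm{\partial_tu}^2+c^2\norm{\LL_b^\ell u}^2.
\end{equation}
For $j+q\leq k$ put $e_{j,q}=\norm{z^\ell\partial_t^j\nabla^{q+2\ell}u}+\norm{\partial_t^{j+1}\nabla^qu}$. By \eqref{orth} and \eqref{ell2}, $e_{j,0}\leq C\norm{L_0u}_k$. For $q\geq1$ we trade a space derivative for a time derivative. By \eqref{ell2}, and then by \eqref{hardy} and $z\leq1$,
\[
e_{j,q}\leq C\norm{L_0u}_k+C\norm{\partial_t^{j+1}\nabla^qu}\leq C\norm{L_0u}_k+Ce_{j+1,q-1}.
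\]
Induction on $q$ and Lemma \ref{lem:sob}(i) finish the proof.
\end{proof}

\begin{lemma}[Variable coefficients and localization]\label{lem:loc}
Let
\[
L=\partial_t-\sum_{\abs\alpha\leq2\ell}a_\alpha(t,y)z^{(\abs\alpha-\ell)_+}\partial^\alpha
\]
have smooth coefficients, with $\sum_{\abs\alpha\geq\ell}a_\alpha(0)z^{\abs\alpha-\ell}\partial^\alpha=-c(-\LL_b)^\ell$. For $r_0$ small enough,
\begin{equation}\label{var}
\norm{\D u}_M\leq C\norm{Lu}_M
\end{equation}
for test functions supported in $Q_{r_0}$. Moreover, for smooth $u$ and $\frac{r_0}2\leq r<r'=r+\delta\leq r_0$,
\begin{multline}\label{loc}
\norm{\D u}_{M,r}\leq C\norm{Lu}_{M,r'}+C\sum_{k<M}\delta^{k-M}\norm{\D u}_{k,r'}\\
+C\sum_{k\leq M}\sum_{i=1}^{2\ell}\delta^{k-M-i}\norm{\D_iu}_{k,r'}.
\end{multline}
\end{lemma}

\begin{proof}
For test functions supported in $Q_{r_0}$, \eqref{hardy} gives $\norm g\leq Cr_0\norm{\partial_zg}$. Thus $\norm{\D u}_{M-1}$, and $\norm{\partial^\alpha u}_M$ for $\abs\alpha<\ell$, are at most $Cr_0\norm{\D u}_M$. Since also $\abs{a_\alpha-a_\alpha(0)}\leq Cr_0$, we get $\norm{(L-L_0)u}_M\leq Cr_0\norm{\D u}_M$ with $C$ independent of $r_0$. Lemma \ref{lem:model} then gives \eqref{var}, and we fix $r_0$.

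Apply \eqref{var} to $\chi u$, where $\chi=1$ on $Q_r$, $\chi$ is supported in $Q_{r'}$, and $\abs{\partial_{t,y}^\mu\chi}\leq C\delta^{-\abs\mu}$ for $\abs\mu\leq M+2\ell$. The term $\chi Lu$ produces the first two terms of \eqref{loc}, because $\norm{Lu}_{k,r'}\leq C\norm{\D u}_{k,r'}$. Each term of $[L,\chi]u$ is a smooth function times a derivative of $\chi$ of some order $i\geq1$ times an entry of $\D_iu$. This includes $(\partial_t\chi)u$, as $u$ is an entry of $\D_1u$. These terms give the last sum.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:tan}}

Let $Z=(t,y,\D_0w)$, and apply Lemma \ref{lem:loc} with $a_\alpha=\partial_{\zeta_\alpha}F(Z)$. We take $r_0$ so small that $w$ is smooth on $\overline{Q_{r_0}}$ and that $Z$ stays in a compact subset of the domain of analyticity of $F$. Define
\[
E_N(r)\df\max_{\wt\gamma=N}\norm{T^\gamma(t,y,\D w)}_{M,r},\qquad E_N^*\df\sup_{r_0/2\leq r<r_0}(r_0-r)^NE_N(r),
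\]
where an empty maximum is zero. Each $E_N^*$ is finite. We prove by induction that, for $\kappa$ small and $A$ large,
\begin{equation}\label{ind}
\forall\,N\geq1,\qquad E_N^*\leq\kappa A^N\frac{N!}{(N+1)^2}.
\end{equation}
By Lemma \ref{lem:sob}(iii) this implies the theorem.

{\it Step 1 (Notations).} Once $\kappa$ is fixed, \eqref{ind} holds for $N<N_0\df4\ell(M+1)$ if $A$ is large. Let $N\geq N_0$, and assume \eqref{ind} for smaller indices. Fix $r$ and $\gamma=(j,\alpha')$ with $\wt\gamma=N$, and put
\[
u=T^\gamma w,\quad d=r_0-r,\quad\delta=\frac dN,\quad r'=r+\delta,\quad K=\kappa\Big(\frac Ad\Big)^N\frac{N!}{(N+1)^2}.
\]
Since $(1-1/N)^{-N}\leq4$, the induction hypothesis gives
\begin{equation}\label{drop}
E_{N-s}(r')\leq C(\delta/A)^sK\qquad\text{for }1\leq s\leq N_0/2.
\end{equation}

{\it Step 2 (The nonlinear terms).} We have $T^\gamma(t,y)=0$. Applying $T^\gamma$ to \eqref{gen} therefore gives
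\[
Lu=\sum_{k\geq2}\frac1{k!}\sum_{\substack{\gamma_1+\dots+\gamma_k=\gamma\\ \gamma_a\neq0}}\frac{\gamma!}{\gamma_1!\cdots\gamma_k!}\,F^{(k)}(Z)\big(T^{\gamma_1}Z,\dots,T^{\gamma_k}Z\big).
\]
By analyticity, $\norm{F^{(k)}(Z)}_{M,r_0}\leq C^{k+1}k!$. All the $\wt{\gamma_a}$ are less than $N$. Lemma \ref{lem:sob}(iii), the induction hypothesis, and \eqref{A1}, \eqref{A2} from Appendix \ref{app:comb} yield, for small $\kappa$,
\begin{equation}\label{nonlin}
\norm{Lu}_{M,r'}\leq C\sum_{k\geq2}(C\kappa)^k\Big(\frac Ad\Big)^N\frac{N!}{(N+1)^2}\leq C\kappa K.
\end{equation}

{\it Step 3 (The cut-off terms).} As $N\geq N_0$, either $\abs{\alpha'}\geq M+2\ell$ or $j\geq M+1$.

In the first case we move $i$ tangential derivatives from $T^\gamma$ into $\D_i$, and $M-k$ others into the Sobolev norm. This gives
\[
\norm{\D u}_{k,r'}\leq CE_{N-(M-k)}(r'),\qquad\norm{\D_iu}_{k,r'}\leq CE_{N-(M-k+i)}(r').
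\]
By \eqref{drop}, the two sums in \eqref{loc} are at most $CK/A$.

In the second case we move time derivatives instead. Since $\partial_tw$ is an entry of $\D w$,
\[
\norm{\D u}_{k,r'}\leq CE_{N-2\ell(M-k)}(r'),\qquad\norm u_{k,r'}\leq CE_{N-2\ell(M-k+1)}(r').
\]
Lemma \ref{lem:sob}(ii), with $\eps\delta$ in place of $\eps$, gives
\[
\delta^{-i}\norm{\D_iu}_{k,r'}\leq C\eps\norm{\D u}_{k,r'}+C\eps^{-2\ell}\delta^{-2\ell}\norm u_{k,r'}.
\]
By \eqref{drop} and $\delta\leq1$, the two sums in \eqref{loc} are at most $C\eps E_N(r')+C\eps^{-2\ell}K/A$. It is the factor $\delta^{-2\ell}$ that forces the weight $2\ell$ for $\partial_t$.

{\it Step 4.} Insert these bounds and \eqref{nonlin} into \eqref{loc}, multiply by $d^N$, and take the supremum over $\gamma$ and $r$. We obtain
\[
E_N^*\leq C\eps E_N^*+C\Big(\kappa+\frac{\eps^{-2\ell}}A\Big)\kappa A^N\frac{N!}{(N+1)^2}.
\]
Choose $\eps$ and $\kappa$ small, and then $A$ large. This proves \eqref{ind}. \qed

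\section{Proof of Theorem \ref{thm:CK}: the normal variable}\label{sec:normal}

In this section $\wt\gamma=\sigma j+\abs{\alpha'}$, with $\sigma$ as in Theorem \ref{thm:CK}.

\subsection{An algebra with shrinking radius}

Put $\Phi(\theta)\df\sum_{k\geq0}\theta^k/(k+1)^2$.

\begin{definition}
Let $R\geq1$ and $0<\eps\leq1/R$, and let $\mathcal Z$ be either the interval $0\leq z<\eps^2$ or the complex disc $\abs z<\eps^2$. The Banach space $\E$ consists of the functions $f$ on $\{\abs t,\abs{y_i}<\eps\}\times\mathcal Z$ for which all $T^\gamma f$ are continuous, holomorphic in $z$ in the case of the disc, and
\[
\abs f_\E\df\sup_{\gamma,\,t,\,y',\,z}\frac{\abs{T^\gamma f}}{R^{\wt\gamma}\Phi^{(\wt\gamma)}(\theta)}<\infty,\qquad\theta\df\frac{\abs z^{1/2}}\eps.
\]
\end{definition}

Thus the Gevrey radius in $(t,y')$ decreases as $\theta$ grows from $0$ to $1$. Leibniz's formula and \eqref{A1} give, with $N=\wt\gamma$,
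\[
\abs{T^\gamma(fg)}\leq\abs f_\E\abs g_\E R^N(\Phi^2)^{(N)}(\theta).
\]
By \eqref{A2} it follows that
\begin{equation}\label{alg}
\abs{fg}_\E\leq16\abs f_\E\abs g_\E.
\end{equation}
Since $\Phi^{(N)}(\theta)\geq N!/(N+1)^2$, we also have the following smallness property. If $f$ is a fixed function with $f(0)=0$ and $\abs{T^\gamma f}\leq C^{\wt\gamma+1}\wt\gamma!$ near the origin, and with the required continuity or holomorphy, then
\begin{equation}\label{small}
\abs f_\E\to0\qquad\text{as }R\to\infty\text{ and }\eps R\to0.
\end{equation}

\subsection{Inversion of the normal operator}

Let $P\df(z\partial_z^2+b\partial_z)^\ell$ and $D\df z\partial_z$. For $a>0$, the inverse of $D+a$ on functions continuous at $z=0$ is the average
\[
\mathsf A_ag(z)\df\int_0^1\lambda^{a-1}g(\lambda z)\,d\lambda.
\]
Since $P(z^\ell f)=\prod_{i=1}^\ell(D+i)(D+i-1+b)f$, the operator
\[
Sg\df z^\ell\prod_{i=1}^\ell\mathsf A_i\mathsf A_{i-1+b}\,g
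\]
satisfies $PSg=g$. Also $SPu=u$ for every smooth $u$ which vanishes to order $\ell$ on $z=0$.

\begin{lemma}[Exchange of normal for time derivatives]\label{lem:S}
Let $g\in\E$ and $u=Sg$. The entries $z^{q-\ell}\partial_z^qu$, $\ell\leq q\leq2\ell$, of $\D u$ have norm at most $C\abs g_\E$, and on $z=0$ they are constant multiples of $g$. All other entries of $\D u$ have norm at most $C\eps R\abs g_\E$ and vanish on $z=0$.
\end{lemma}

\begin{proof}
Let $\mathsf B$ be a product of $s\leq2\ell$ of the above averages. Let $\wt{\gamma_0}=i\leq s$, and let $p\geq i/2$ be an integer. We claim that
\begin{equation}\label{gain}
\abs{z^pT^{\gamma_0}\mathsf Bg}_\E\leq C\eps^{2p}R^i\abs g_\E.
\end{equation}
Indeed, let $N=\wt\gamma$ and write $\Phi^{(N+i)}(\theta)=\sum c_k\theta^k$, where $c_k\geq0$. The average $\mathsf A_a$ multiplies $\theta^k$ by $(a+k/2)^{-1}\leq C/(k+1)$, and $\abs z^p\leq\eps^{2p}\theta^i$. Therefore
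\[
\abs{z^pT^{\gamma+\gamma_0}\mathsf Bg}\leq C\eps^{2p}R^{N+i}\abs g_\E\sum_k\frac{c_k\theta^{k+i}}{(k+1)\cdots(k+i)}.
\]
The last sum is an $i$-fold primitive of $\Phi^{(N+i)}$, and is at most $\Phi^{(N)}(\theta)$. This proves \eqref{gain}.

For $0\leq q\leq2\ell$,
\[
z^{q-\ell}\partial_z^qu=(D+\ell)\cdots(D+\ell-q+1)\prod_{i=1}^\ell\mathsf A_i\mathsf A_{i-1+b}\,g.
\]
As $D\mathsf A_a=1-a\mathsf A_a$, this is a linear combination of terms $\mathsf Bg$ with $s\geq2\ell-q$. For $\alpha=(\alpha',q)$ with $\abs\alpha\leq2\ell$, the corresponding entry of $\D_0u$ equals
\[
z^p\partial_{y'}^{\alpha'}\big(z^{q-\ell}\partial_z^qu\big),\qquad p=\max(\abs\alpha,\ell)-q\geq\abs{\alpha'}.
\]
Here $\abs{\alpha'}\leq2\ell-q$, so \eqref{gain} applies. We have $p=0$ exactly when $\alpha'=0$ and $q\geq\ell$. Otherwise $\eps^{2p}R^{\abs{\alpha'}}\leq\eps R$. Finally, $\partial_tu=z^\ell\partial_t\mathsf Bg$ with $s=2\ell$, and \eqref{gain} applies with $p=\ell$ and $i=\sigma$ precisely because $\sigma\leq2\ell$.
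\end{proof}

\begin{proof}[Completing the proof of Theorem \ref{thm:CK}]
Let $\zeta^0=\D_0w^0(0)$, and look for $w=w^0+u$ with $u=Sg$. By \eqref{adm}, the part of $\partial_\zeta F(0,0,\zeta^0)\cdot\D_0u$ that involves the entries $z^{q-\ell}\partial_z^qu$, $q\geq\ell$, equals $-c(-1)^\ell Pu=-c(-1)^\ell g$. Call the remaining part $\Lambda_0g$. Then \eqref{gen} is equivalent to
\begin{multline}\label{fix}
c(-1)^\ell g=\big[F(t,y,\D_0w^0)-\partial_tw^0\big]+\big[\Lambda_0g-\partial_tu\big]\\
+\big[F(t,y,\D_0w^0+\D_0u)-F(t,y,\D_0w^0)-\partial_\zeta F(0,0,\zeta^0)\cdot\D_0u\big].
\end{multline}
Let $\eta$ be the largest of $\eps R$ and the norms in $\E$ of $t$, $y$ and $\D w^0-\D w^0(0)$. By \eqref{small}, $\eta$ can be made arbitrarily small. Consider the closed set
\[
\mathcal B=\{g\in\E:\ \abs g_\E\leq\varrho,\ g(0)=0\}.
\]
Expand $F$ in its power series at $(0,0,\zeta^0)$, and use \eqref{alg} and Lemma \ref{lem:S}. The first bracket in \eqref{fix} has norm at most $C\eta$, because $w^0$ solves \eqref{gen} at the origin. The second is linear in $g$ with norm at most $C\eta$. The third vanishes for $g=0$ and has Lipschitz constant at most $C(\eta+\varrho)$ on $\mathcal B$. All three vanish at the origin. Hence, for $\varrho$ small and $\eta$ small compared with $\varrho$, equation \eqref{fix} is a fixed point problem for a contraction of $\mathcal B$. This holds for both choices of $\mathcal Z$, with the same parameters.

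Take first the disc. The fixed point is holomorphic in $z$, and it is real for real $z$ because the iterates starting from $0$ are. For $\theta\leq\frac12$ we have $\Phi^{(N)}(\theta)\leq2^{N+1}N!$. Cauchy's estimates in $z$ then show that $w\in G^{\sigma,1}$, and \eqref{data} holds.

For uniqueness we may assume $\sigma=2\ell$, since $G^{1,1}\subset G^{2\ell,1}$. Let $\tilde w$ be a smooth solution in $Q_r$ satisfying \eqref{data}. Then $\D_0\tilde w(0)=\zeta^0$. The function $\tilde g=P(\tilde w-w^0)$ vanishes at the origin and satisfies $\tilde w=w^0+S\tilde g$. It is a linear combination of entries of $\D(\tilde w-w^0)$. By Theorem \ref{thm:tan} and \eqref{small}, it therefore belongs to $\mathcal B$, with $\mathcal Z$ the interval, once $R$ is large and $\eps R$ is small. It solves \eqref{fix}, and so does the restriction of the holomorphic fixed point. The two coincide.
\end{proof}

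\section{Proof of Theorem \ref{thm:time}: analyticity in time}\label{sec:time}

The loss in Step 3 of the proof of Theorem \ref{thm:tan} came from the spatial cut-off. When the support is compact, this cut-off can be avoided. We work near a time in $I$, which we take to be $0$.

{\it Step 1 (A fixed domain).} Let $\Omega=\{v(0,\cdot)>0\}$. By Theorem \ref{thm:space} and interior analyticity \cite{Fr}, $v|_{\{v>0\}}$ extends to a smooth function near $\{0\}\times\overline\Omega$ which is analytic in $x$, uniformly in $t$. We still call it $v$, and put $v_0=v(0,\cdot)$. We use a variant of the changes of variables in \cite{Ko,Se}. Since $v_0+\abs{\nabla v_0}^2>0$ on $\overline\Omega$, the relation
\begin{equation}\label{glob}
v(t,X)=(1+w)v_0(y),\qquad X=y-w\nabla v_0(y),
\end{equation}
defines a smooth function $w(t,y)$ near $\{0\}\times\overline\Omega$, with $w(0,\cdot)=0$. It is analytic in $y$, uniformly in $t$.

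Define $\D_i$ on $\Omega$ by \eqref{defD} with $v_0$ in place of $z$. Differentiating \eqref{glob}, we see that $(\nabla v)\circ X$ is an analytic function of $(y,w,\nabla w)$, and that
\[
(\partial_tv)\circ X=\Lambda\partial_tw,\qquad\Lambda\df v_0+\nabla v_0\cdot(\nabla v)\circ X>0.
\]
The count of derivatives made in Lemma \ref{lem:hod}, now with $\sum(k_a-1)\leq k-1$, shows that
\begin{equation}\label{geq}
\partial_tw=F(y,\D_0w),
\end{equation}
with $F$ analytic near $\overline\Omega\times\{0\}$.

{\it Step 2 (The linearized operator).} Let $L$ be the linearization of \eqref{geq} at $w$. By \eqref{glob}, a variation $u$ of $w$ produces a variation $\dot v$ of $v$ with $\dot v\circ X=\Lambda u$. Hence $\Lambda Lu$ is the linearization of \eqref{pme} or \eqref{tfe}, applied to $\dot v$ and composed with $X$. At $t=0$ we have $X=y$ and
\[
\partial_t\dot v=\partial_t(\Lambda u)+w_t\nabla v_0\cdot\nabla(\Lambda u).
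\]
For \eqref{pme}, $w_t=1$ on $\partial\Omega$ at $t=0$. Consequently, at $t=0$ and modulo smooth multiples of entries of $\D_1u$, the operator $L$ equals
\[
\partial_t-\big((m-1)v_0\Delta+\nabla v_0\cdot\nabla\big)\qquad\text{or}\qquad\partial_t+\big(v_0\Delta+2\nabla v_0\cdot\nabla\big)^2,
\]
respectively. Near $y_0\in\partial\Omega$, use orthonormal coordinates $y'$ on the tangent plane together with $z=v_0/\abs{\nabla v_0(y_0)}$. Entries of $\D_1u$ either have order less than $\ell$ or carry a spare factor $z$. So $L$ satisfies the hypothesis of Lemma \ref{lem:loc}, with $b$ as in Lemma \ref{lem:hod}, which does not depend on $y_0$. Near an interior point, $L$ is a small perturbation of an operator $\partial_t+c(-\Delta)^\ell$, and \eqref{var} holds for functions with small support by the Fourier transform.

{\it Step 3 (Time derivatives).} Let $\norm\cdot_{k,r}$ now be the Sobolev norm on $\{\abs t<r\}\times\Omega$ with weight $v_0^{b-1}$. Take a fixed partition of unity on $\overline\Omega$, subordinate to the neighborhoods of Step 2, and let $u$ be smooth and supported in $\abs t<r_0$. Applying \eqref{var} to each piece and Lemma \ref{lem:sob}(ii) to the commutators, we get, for small $r_0$,
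\[
\norm{\D u}_{M,r_0}\leq C\norm{Lu}_{M,r_0}+C\norm u_{M,r_0},
\]
with $C$ independent of $r_0$. Since $\norm u_{M,r_0}\leq2r_0\norm{\partial_tu}_{M,r_0}$, the last term can be absorbed, and we fix $r_0$. A cut-off in $t$ alone then gives, for any smooth $u$ and $r'=r+\delta\leq r_0$,
\[
\norm{\D u}_{M,r}\leq C\norm{Lu}_{M,r'}+C\sum_{k<M}\delta^{k-M}\norm{\D u}_{k,r'}+C\sum_{k\leq M}\delta^{k-M-1}\norm u_{k,r'}.
\]
Take $u=\partial_t^Nw$, and put $E_N(r)=\norm{\partial_t^N\D w}_{M,r}$. Each term of the two sums is at most $C\delta^{-s}E_{N-s}(r')$ for some $1\leq s\leq M+1$. The induction \eqref{ind} therefore goes through with $\sigma=1$ and pure time derivatives: \eqref{drop} and \eqref{nonlin} are unchanged, and the sums are at most $CK/A$. We conclude that
\[
\abs{\partial_t^N\D w}\leq C^{N+1}N!\qquad\text{on }\{\abs t\leq r_0/2\}\times\overline\Omega.
\]

{\it Step 4.} A smooth function on a product of open sets is analytic if its pure derivatives in each of the two groups of variables satisfy locally uniform analytic bounds \cite{Br}. By Steps 1 and 3, $w$ is thus analytic in $(t,y)$ for $y\in\Omega$. The same holds for the restrictions of $w$ and $\nabla w$ to the analytic manifold $\{\abs t<r_0/2\}\times\partial\Omega$. By \eqref{glob}, $v$ is analytic at interior points, the free boundary $X(t,\partial\Omega)$ is analytic in $(t,x)$, and so is the trace of $\nabla v$ on it. Theorem \ref{thm:char}(iii) completes the proof. \qed

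\appendix

\section{Two combinatorial inequalities}\label{app:comb}

Let $\gamma=(j,\alpha')$ and $N=\wt\gamma=N_1+\dots+N_k$. Then
\begin{equation}\label{A1}
\sum_{\substack{\gamma_1+\dots+\gamma_k=\gamma\\ \wt{\gamma_a}=N_a}}\frac{\gamma!}{\gamma_1!\cdots\gamma_k!}\leq\frac{N!}{N_1!\cdots N_k!}.
\end{equation}
Indeed, the two sides are the coefficients of $\xi_1^{N_1}\cdots\xi_k^{N_k}$ in $(\sum\xi_a^\sigma)^j(\sum\xi_a)^{\abs{\alpha'}}$ and in $(\sum\xi_a)^N$. The second polynomial dominates the first coefficientwise, because $\sigma$ is a positive integer.

Next,
\begin{equation}\label{A2}
\sum_{N_1+\dots+N_k=N}\ \prod_{a=1}^k\frac1{(N_a+1)^2}\leq\frac{16^{k-1}}{(N+1)^2}.
\end{equation}
For $k=2$, one of the two indices is at least $N/2$, so the sum is at most $8(N+1)^{-2}\pi^2/6$. The general case follows by induction on $k$.

\section{Properties of the weighted Sobolev norms}\label{app:sob}

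\begin{proof}[Proof of Lemma \ref{lem:sob}]
(i) Apply a derivative $\partial_t^j\partial^\beta$, with $j+\abs\beta\leq k$, to an entry of $\D_iu$. The result is a sum of terms $z^a\partial_t^j\nabla^qu$ with
\[
q\leq\abs\beta+2\ell-i,\qquad q-a\leq\abs\beta+\ell-i.
\]
Use \eqref{hardy} until the spatial order reaches $\abs\beta+2\ell-i$. The exponent of $z$ is then at least $\ell$, and since $z\leq1$ the inequality follows.

For the reverse inequality, let $\abs\alpha=\ell+a$ with $0\leq a\leq\ell$, and let $\abs\mu\leq k$. By Leibniz's formula, $z^a\partial^\alpha\partial_{t,y}^\mu u-\partial_{t,y}^\mu(z^a\partial^\alpha u)$ is a combination of terms $z^{a'}\partial^{\tilde\alpha}\partial_{t,y}^{\tilde\mu}u$ with $a'<a$, $\abs{\tilde\alpha}=\ell+a'$ and $\abs{\tilde\mu}\leq k$. Induction on $a$ bounds all of these by $C\norm{\D_0u}_k$.

(ii) Extend $u$ by reflections of high order across the faces $\abs{y_i}=r$ and $z=r$, and multiply by a cut-off in $y$. This extension is bounded both for $\norm\cdot_k$ and for $\norm{\D_0\cdot}_k$. The proof of (i) works for each fixed $t$, so it suffices to treat $B_q=\norm{z^\ell\nabla^qg}$ for $g$ compactly supported in $y$. Integration by parts and \eqref{hardy} give
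\[
B_q^2\leq CB_{q-1}\big(B_{q+1}+\norm{z^{\ell-1}\nabla^qg}\big)\leq CB_{q-1}B_{q+1}.
\]
Hence
\[
B_{2\ell-i}\leq CB_{2\ell}^{1-i/2\ell}B_0^{i/2\ell}\leq C\eps^iB_{2\ell}+C\eps^{i-2\ell}B_0.
\]
Apply this to the derivatives of $u$ of order at most $k$, and use (i).

(iii) Extend $f$ in the same way, and also in $t$. Let $s\geq0$ be an integer with $2s\geq b-1$. Applying the unweighted Hardy inequality $s$ times gives $\norm g_{L^2}\leq C\norm{z^s\partial_z^sg}_{L^2}\leq C\norm g_s$. By the Sobolev embedding, $\norm f_{L^\infty(Q_r)}\leq C\norm f_{M_0,r}$ with $M_0=s+n+1$. Take $M=2M_0$. In each term of Leibniz's formula for $fg$, one factor carries at most $M_0$ derivatives and is estimated in $L^\infty$.
\end{proof}

\end{document}
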